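\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,xspace,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\QZ}{\mathrm{QZ}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\lnorm}{\mathcal{LN}}
\newcommand{\sclass}{\mathscr{S}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}

\title{Locally normal subgroups and abstract simplicity\\ of totally disconnected groups}
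\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a non-discrete, compactly generated, topologically simple, totally disconnected locally compact group. We prove that $G$ is abstractly simple if and only if it is perfect, if and only if it fixes no non-trivial element of its structure lattice. Whether or not it is perfect, $G$ has a smallest non-trivial normal subgroup. This subgroup is abstractly simple and contains an infinite commensurated compact locally normal subgroup, so property (S1) of Caprace--Reid--Willis always holds. In particular, the locally hereditarily just infinite groups in this class are abstractly simple. These results follow from a theorem on products of commutators that is valid in every totally disconnected locally compact group. It also shows that a perfect compactly generated totally disconnected locally compact group without non-trivial discrete quotients has no proper dense normal subgroup.
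\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the normal subgroups of a totally disconnected locally compact (\tdlc) group that are not closed. We show that they are governed by the compact locally normal subgroups introduced by Caprace, Reid and Willis in \cite{CRW1}. The main application is to the class $\sclass$ of non-discrete, compactly generated, topologically simple \tdlc groups. For these groups the abelianisation turns out to be the only obstruction to abstract simplicity.

Throughout, normal subgroups are not assumed to be closed. The subgroup $[G,G]$ is generated by the commutators, with no closure taken, and $G$ is \defbold{perfect} if $G=[G,G]$.

\subsection{Background}

A topologically simple connected locally compact group is a simple Lie group with trivial centre, and so it is simple as an abstract group. Topologically simple \tdlc groups can have proper dense normal subgroups \cite{Willis}, but the standard examples are not compactly generated. The relationship between topological and abstract simplicity in $\sclass$ is the first of the three problems around which \cite{CRW2} is organised; see also \cite[Question~40]{Nikolov}. It matters for the decomposition theory of Caprace--Monod \cite{CM}, because a product of closed normal subgroups may be dense without being closed.

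For particular families, abstract simplicity has been proved using their special features: see Tits \cite{Tits} for isotropic algebraic groups, and Carbone--Ershov--Ritter \cite{CER} and Marquis \cite{Marquis} for complete Kac--Moody groups. The class $\sclass$ is now known to contain uncountably many local isomorphism types \cite{Many}.

The general approach of \cite{CRW1,CRW2} uses \defbold{locally normal} subgroups, meaning those with open normaliser. The commensurability classes of compact locally normal subgroups form the \defbold{structure lattice} $\lnorm(G)$, on which $G$ acts by conjugation. Its least and greatest elements are written $0$ and $\infty$. As explained in \cite[\S1.3]{CRW2}, a group $G \in \sclass$ is abstractly simple exactly when it has both of the following properties.
\begin{description}
\item[(S1)] Each non-trivial normal subgroup of $G$ contains an infinite compact locally normal subgroup that is commensurated by $G$.
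\item[(S2)] The only fixed points of $G$ in $\lnorm(G)$ are $0$ and $\infty$.
\end{description}
The difficulty with (S1) is that an infinite compact subgroup must be found inside a subgroup about which nothing topological is known. In \cite[\S1.8]{CRW2} this is achieved in two cases. The first is when $G$ has non-trivial centraliser lattice, where micro-supported actions and contraction groups are available. The second is when the compact open subgroups of $G$ are topologically finitely generated, which is the setting of the work of Nikolov--Segal \cite{NS}; compare \cite[Proposition~41]{Nikolov}. For three of the five types into which $\sclass$ is divided in \cite[Table~1]{CRW2}, property (S1) was left open. So was the abstract simplicity of the groups with $\lnorm(G)=\{0,\infty\}$, that is, the \defbold{locally hereditarily just infinite} groups.

\subsection{Compactly generated simple groups}

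Our main result needs no hypothesis on the local structure.

\begin{thmintro}[See \S\ref{sec:proofs}]\label{intro:main}
For $G \in \sclass$, the following are equivalent.
\begin{enumerate}[(i)]
\item $G$ is abstractly simple.
\item $G$ is perfect.
\item The only fixed points of $G$ in $\lnorm(G)$ are $0$ and $\infty$.
\item Every homomorphism from $G$ to a compact group, continuous or not, is trivial.
\end{enumerate}
\end{thmintro}

We do not assert that every group in $\sclass$ is perfect. The next theorem applies to all of them, and includes (S1).

\begin{thmintro}[See \S\ref{sec:lattice}]\label{intro:monolith}
Let $G \in \sclass$.
\begin{enumerate}[(i)]
\item $G$ has a smallest non-trivial normal subgroup $S$, and $S$ is abstractly simple.
\item $S$ contains an infinite commensurated compact locally normal subgroup $K$ of $G$. The class of $K$ is the least non-zero fixed point of $G$ in $\lnorm(G)$.
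\item With the group topology in which $K$ is a compact open subgroup, $S$ belongs to $\sclass$.
\item If $G$ is compactly presented, then $S=[G,G]$.
\end{enumerate}
\end{thmintro}

Abstract simplicity can therefore often be read off from one compact open subgroup.

\begin{corintro}[See \S\ref{sec:proofs}]\label{intro:local}
Let $G \in \sclass$. Suppose that $G$ is locally hereditarily just infinite, or that $\overline{[U,U]}$ is open for some compact open subgroup $U$. Then $G$ is abstractly simple.
\end{corintro}

The second criterion was obtained in \cite[\S1.8]{CRW2} under the additional assumption that $U$ is topologically finitely generated.

\subsection{Dense normal subgroups in general}

The equivalence of (i) and (ii) in Theorem~\ref{intro:main} is a case of a statement that does not involve simplicity.

\begin{thmintro}[See Theorem~\ref{thm:perfect}]\label{intro:perfect}
Let $G$ be a compactly generated \tdlc group with no non-trivial discrete quotient. Then $G$ has a smallest dense normal subgroup, and this subgroup is equal to $G$ if and only if $G$ is perfect.
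\end{thmintro}

Part of the theory does not require compact generation either. Write $\Res(G)$ for the intersection of the open normal subgroups of $G$. A \tdlc group is a \defbold{SIN group} if its compact open normal subgroups form a base of identity neighbourhoods.

\begin{thmintro}[See \S\ref{sec:core}]\label{intro:core}
Every \tdlc group $G$ has a canonical normal subgroup $G^\flat$, generated by compact locally normal subgroups, with the following properties.
\begin{enumerate}[(i)]
\item $G^\flat$ is contained in every dense subgroup that it normalises, and hence in every dense subnormal subgroup of $G$.
\item The closure of $G^\flat$ is the closed subgroup generated by the groups $\Res(O)$, where $O$ ranges over the compactly generated open subgroups of $G$. We have $G^\flat=1$ if and only if every such $O$ is a SIN group.
\item If $G$ is topologically simple and $G^\flat \neq 1$, then $G^\flat$ is abstractly simple and is the smallest non-trivial normal subgroup of $G$.
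\end{enumerate}
\end{thmintro}

Part (iii) covers the topologically simple groups in the class $\mathscr R$ of Caprace--Reid--Wesolek \cite{CRWes}, and all second-countable topologically simple \tdlc groups that are not elementary in the sense of Wesolek \cite{Wes}.

The model for Theorem~\ref{intro:core} is \cite{CRWTits}, where (i) and (iii) are proved for the \defbold{Tits core} $G^\dagger$, the subgroup generated by the closures of the contraction groups. To apply that result one must first find a non-trivial contraction group, which for $\sclass$ is another of the problems of \cite{CRW2}. By contrast, the non-triviality of $G^\flat$ for $G\in\sclass$ is immediate from (ii).

\subsection{Products of conjugacy classes}

The conclusion of (S1) also holds with a bound that is uniform over all conjugacy classes.

\begin{thmintro}[See \S\ref{sec:classes}]\label{intro:classes}
Let $G \in \sclass$ and let $K$ be as in Theorem~\ref{intro:monolith}. There is an integer $n$ such that, for every $g \in G \smallsetminus \{1\}$, each element of $K$ is a product of at most $n$ conjugates of $g^{\pm1}$. If $G$ is perfect, the same holds for any compact subset of $G$ in place of $K$, with $n$ depending on the subset.
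\end{thmintro}

\subsection{The method}

To a compact open subgroup $U$ and a compact generating set we attach a compact subgroup $K \le U$, which is a local version of the discrete residual. Theorem~\ref{thm:commutator} states that each element of $K$ is a product of boundedly many commutators $[x,a_i]^{\pm 1}$ with $x \in K$. Here the $a_i$ are \emph{arbitrary} representatives of finitely many cosets of $U$, so they can be chosen in any dense subgroup.

We prove this by computing the Fourier transform, on $U$, of the distribution of a random product of such commutators. This follows Frobenius's classical count of commutators in a finite group. The difference is that the $a_i$ need not normalise $U$, and the Fourier coefficients are built from intertwining operators of the kind considered by Mackey. A non-zero coefficient forces the kernel of the representation to be invariant, near the identity, under all the generators, and such a kernel must contain $K$. Neither the results of \cite{NS} nor the classification of finite simple groups are used.

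\section{Stable subgroups}

\subsection{Frames}

All topological groups are Hausdorff. We write $x^g=g\inv xg$ and $[x,g]=x\inv x^g$. A subgroup $L$ is \defbold{commensurated} by a group $H$ if $L \cap L^h$ has finite index in $L$ for all $h \in H$. The \defbold{quasi-centre} $\QZ(G)$ is the set of elements of $G$ with open centraliser.

\begin{defn}
A \defbold{frame} in a \tdlc group $G$ is a pair $(U,\Sigma)$, where $U$ is a compact open subgroup and $\Sigma$ is a compact subset such that
\[ U \subseteq \Sigma = \Sigma\inv = U\Sigma U. \]
Given a frame, set $U_0=U$ and $U_{n+1} = \bigcap_{s \in \Sigma} U_n^s$ for $n \ge 0$.
\end{defn}

The subgroup $\langle \Sigma \rangle$ is open and compactly generated. Conversely, given a compactly generated open subgroup $O$ and any compact open subgroup $U \le O$, there is a frame $(U,\Sigma)$ with $\langle \Sigma \rangle = O$.

The set $\Sigma$ is a finite union of left cosets of $U$, and also of right cosets. By induction, the $U_n$ form a descending chain of open normal subgroups of $U$. Since $\Sigma$ is symmetric,
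\begin{equation}\label{eq:shift}
U_{n+1} \le U_n^s \quad\text{and}\quad U_{n+1}^s \le U_n \qquad (s \in \Sigma,\ n \ge 0).
\end{equation}
The intersection of the $U_n$ is the normal core of $U$ in $\langle \Sigma \rangle$.

For the rest of this section, fix a frame $(U,\Sigma)$ and let $O = \langle \Sigma \rangle$.

\begin{defn}
A subgroup $N$ is \defbold{stable} if it is a closed subgroup of $U_1$ and
\[ N^s \cap U_1 \le N \quad\text{for all } s \in \Sigma. \]
\end{defn}

The subgroups $1$ and $U_1$ are stable, and so is $M \cap U_1$ for every closed normal subgroup $M$ of $O$. Any intersection of stable subgroups is stable.

\begin{lem}\label{lem:stable}
A stable subgroup $N$ is normal in $U$ and commensurated by $O$. Moreover $(N \cap U_2)^s \le N$ for all $s \in \Sigma$.
\end{lem}

\begin{proof}
Normality holds because $U \subseteq \Sigma$ and $U$ normalises $U_1$. By \eqref{eq:shift} we have $(N \cap U_2)^s \le N^s \cap U_1 \le N$. Applying this to $s$ and to $s\inv$ shows that $N \cap N^s$ is open in both $N^s$ and $N$. The commensurator of $N$ is a subgroup, so it contains $O$.
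\end{proof}

\subsection{The residual of a frame}

\begin{defn}
The \defbold{residual} $K(U,\Sigma)$ of the frame is the intersection of all open stable subgroups.
\end{defn}

Write $K=K(U,\Sigma)$. This subgroup is stable, so it is compact, locally normal and commensurated by $O$. The open stable subgroups are closed under finite intersections. By compactness, every open set containing $K$ therefore contains one of them.

The next lemma says that repeating the construction inside $K$ gives nothing smaller.

\begin{lem}\label{lem:minimal}
Let $L$ be a stable subgroup of $K$ that is open in $K$. Then $L=K$. In particular, $K$ is either trivial or infinite.
\end{lem}

\begin{proof}
Choose an open normal subgroup $V$ of $U$ with $V \le U_1$ and $K \cap V \le L$. Then $K \cap LV = L$. Let $W = \bigcap_{s \in \Sigma} V^s$. This is an open normal subgroup of $U$, with $W \le V$ and $W^s \le V$ for all $s \in \Sigma$. Choose an open stable subgroup $N \le KW$, and put $N' = N \cap LV$. Then $N'$ is open and
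\[ N' \le KW \cap LV = (K \cap LV)W = LW. \]

We claim that $N'$ is stable. Let $z \in N'$ and $s \in \Sigma$ be such that $z^s \in U_1$. Since $N$ is stable, $z^s \in N$. Write $z=lw$ with $l \in L$ and $w \in W$. We have $w^s \in V \le U_1$, so $l^s \in U_1$, and hence $l^s \in L$ because $L$ is stable. Thus $z^s \in LV$, which proves the claim.

It follows that $K \le N' \le LV$, and so $K=L$. If $K$ is finite, we may take $L=1$.
\end{proof}

\begin{lem}\label{lem:res}
The closure $R$ of $\langle K^g \mid g \in O \rangle$ is equal to $\Res(O)$. Moreover, $K=1$ if and only if $O$ is a SIN group.
\end{lem}

\begin{proof}
If $M$ is an open normal subgroup of $O$, then $M \cap U_1$ is open and stable, so $K \le M$. Hence $R \le \Res(O)$. In particular $K=1$ if $O$ is a SIN group.

Let $V \le U_2$ be an open normal subgroup of $U$, and choose an open stable subgroup $N \le KV$. Since $K \le N$, we have $N = K(N \cap V)$, and thus $RN = R(N \cap V)$. Lemma~\ref{lem:stable} gives $(RN)^s \le RN$ for all $s \in \Sigma$. So $RN$ is an open normal subgroup of $O$ contained in $RV$. As $R$ is closed, it is the intersection of the groups $RV$, and therefore $\Res(O) \le R$. If $K=1$, then $RN=N$ is a compact open normal subgroup of $O$ contained in $V$, so $O$ is a SIN group.
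\end{proof}

Lemma~\ref{lem:res} refines the result of Caprace--Monod \cite[Corollary~4.1]{CM} that compactly generated residually discrete \tdlc groups are SIN groups.

\section{Products of commutators}

\subsection{The commutator theorem}

\begin{thm}\label{thm:commutator}
Let $(U,\Sigma)$ be a frame in a \tdlc group, with residual $K$. Let $a_1,\dots,a_d$ be any elements such that $\Sigma = a_1U \cup \dots \cup a_dU$. Then every element of $K$ has the form
\[ [x_1,a_1][y_1,a_1]\inv \, [x_2,a_2][y_2,a_2]\inv \cdots [x_d,a_d][y_d,a_d]\inv \]
with $x_i,y_i \in K$.
\end{thm}

\begin{proof}
Since $K \le U_1$, we have $K^s \le U$ for all $s \in \Sigma$. The displayed product therefore defines a continuous map $\Phi \colon K^{2d} \to U$. Let $\nu$ be the image under $\Phi$ of the Haar probability measure of $K^{2d}$. The support of $\nu$ is the image of $\Phi$, and it contains the identity.

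Let $\pi$ be a continuous irreducible unitary representation of $U$ on a space $\mcH$. As $U$ is profinite, $\mcH$ is finite-dimensional and $\ker\pi$ is open. Write $\pi(\nu) = \int_U \pi(u)\, d\nu(u)$.

\medskip
\noindent\emph{Claim. If $\pi(\nu) \neq 0$, then $K \le \ker \pi$.}
\medskip

For $s \in \Sigma$, define a unitary representation $\pi_s$ of $K$ on $\mcH$ by $\pi_s(k) = \pi(k^s)$. Thus $\pi_1$ is the restriction of $\pi$ to $K$. For $u \in U$, the representations $\pi_{su}$ and $\pi_s$ are equivalent by means of $\pi(u)$. Put
\[ T_i = \int_K \pi(x\inv x^{a_i})\, dx \qquad (1 \le i \le d). \]
The adjoint $T_i^*$ is the average of $\pi([y,a_i]\inv)$ over $y \in K$. By Fubini's theorem,
\begin{equation}\label{eq:fourier}
\pi(\nu) = (T_1T_1^*)(T_2T_2^*) \cdots (T_dT_d^*).
\end{equation}
For $k \in K$, the substitution $x \mapsto xk$ gives $T_i = \pi(k)\inv T_i\, \pi(k^{a_i})$. From this equation and its adjoint we obtain
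\[ \pi_1(k)T_i = T_i\,\pi_{a_i}(k), \qquad T_i^*\,\pi_1(k) = \pi_{a_i}(k)T_i^* \qquad (k \in K). \]
So each $T_iT_i^*$ commutes with $\pi_1(K)$, and hence preserves every isotypic component of $\pi_1$.

Suppose that $\pi(\nu) \neq 0$. Then $\pi(\nu)$ is non-zero on the isotypic component $\mcH_\sigma$ of some irreducible representation $\sigma$ of $K$. Each factor $T_iT_i^*$ in \eqref{eq:fourier} preserves $\mcH_\sigma$, so each is non-zero on $\mcH_\sigma$. In particular the intertwining operator $T_i^*$ is non-zero on $\mcH_\sigma$, and therefore $\sigma$ occurs in $\pi_{a_i}$. This holds for every $i$, with the same $\sigma$. Since $\Sigma = \bigcup_i a_iU$, we conclude that
\begin{equation}\label{eq:occurs}
\sigma \text{ occurs in } \pi_t \text{ for every } t \in \Sigma.
\end{equation}

We now show that $N = K \cap \ker\pi$ is stable. Let $z \in N$ and $s \in \Sigma$, and suppose that $w = z^s$ lies in $U_1$. Then $w \in K$, because $K$ is stable. Let $u \in U$. We have $w^u \in K$, the element $t = (su)\inv$ belongs to $\Sigma$, and
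\[ \pi_t(w^u) = \pi(z^{sut}) = \pi(z) = 1. \]
By \eqref{eq:occurs} it follows that $\sigma(w^u)=1$. Thus $\pi(u\inv wu)$ is the identity on $\mcH_\sigma$, which means that $\pi(w)$ is the identity on $\pi(u)\mcH_\sigma$. As $u$ varies these subspaces span $\mcH$, since $\pi$ is irreducible. Hence $w \in N$.

So $N$ is stable, and it is open in $K$. Lemma~\ref{lem:minimal} gives $N=K$, proving the claim.

Now let $k \in K$. By the claim, $\pi(k)\pi(\nu) = \pi(\nu)$ for every irreducible $\pi$. A finite measure on a compact group is determined by its Fourier coefficients, by the Peter--Weyl theorem. Hence $\nu$ is invariant under left translation by $k$. The support of $\nu$ contains $1$, so it contains $k$.
\end{proof}

\begin{cor}\label{cor:contains}
Let $(U,\Sigma)$ be a frame with residual $K$, and let $D$ be a subgroup normalised by $K$ such that $\Sigma \subseteq DU$. Then $K \le D$.
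\end{cor}

\begin{proof}
Every left coset of $U$ in $\Sigma$ meets $D$, so we can take $a_1,\dots,a_d \in D$. For $x \in K$ we then have $[x,a_i] = (a_i\inv)^x a_i \in D$.
\end{proof}

\subsection{The residual core}\label{sec:core}

\begin{defn}
The \defbold{residual core} $G^\flat$ of a \tdlc group $G$ is the subgroup generated by the residuals of all the frames in $G$.
\end{defn}

No closure is taken. The topological automorphisms of $G$ permute the frames, so they preserve $G^\flat$. In particular $G^\flat$ is normal.

\begin{proof}[Proof of Theorem~\ref{intro:core}]
(i) A dense subgroup $D$ satisfies $G=DU$ for every open subgroup $U$. If $G^\flat$ normalises $D$, then $D$ contains the residual of every frame, by Corollary~\ref{cor:contains}. Now suppose that $D$ is dense and $D = D_0 \unlhd D_1 \unlhd \dots \unlhd D_n = G$. If $G^\flat \le D_{i+1}$, then $G^\flat$ normalises the dense subgroup $D_i$, and so $G^\flat \le D_i$. Hence $G^\flat \le D$.

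(ii) The subgroups generated by frames are exactly the compactly generated open subgroups. Since $G^\flat$ is normal, both assertions follow from Lemma~\ref{lem:res}.

(iii) Every non-trivial normal subgroup of $G$ is dense, so it contains $G^\flat$ by (i). Let $D$ be a non-trivial normal subgroup of $G^\flat$. The normaliser of $\overline{D}$ is closed and contains the dense subgroup $G^\flat$, so $\overline{D}$ is normal in $G$. Thus $D$ is dense, and (i) gives $D = G^\flat$.
\end{proof}

\begin{ex}
Let $F$ be a non-trivial finite group, let $\Gamma$ be an infinite finitely generated torsion group, and let $G = U \rtimes \Gamma$, where $U = \prod_\Gamma F$ is compact and open. Every element of $G$ has a positive power in $U$, so all contraction groups are trivial and $G^\dagger=1$. For a frame $(U,\Sigma)$ generating $G$, the stable subgroups are the closed normal subgroups of $G$ contained in $U$. An open one contains some coordinate subgroup, hence all of them, so it is equal to $U$. Thus $U \le G^\flat$.
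\end{ex}

\section{Groups without discrete quotients}\label{sec:nodiscrete}

\subsection{The smallest dense normal subgroup}\label{sec:setup}

Throughout Section~\ref{sec:nodiscrete}, $G$ is a compactly generated \tdlc group with $\Res(G)=G$. Let $U$ be any compact open subgroup, and choose a frame $(U,\Sigma)$ with $\langle \Sigma \rangle = G$. Set
\[ K = K(U,\Sigma), \qquad S = \langle K^g \mid g \in G \rangle, \qquad Q = U/K, \qquad Z = (S \cap U)/K. \]

By Lemma~\ref{lem:res}, $S$ is dense. It is contained in $G^\flat$, so Theorem~\ref{intro:core}(i) shows that $S = G^\flat$ and that $S$ is the smallest dense normal subgroup of $G$. We have $G=SU$, so $Z$ is a dense normal subgroup of the profinite group $Q$, and
\begin{equation}\label{eq:quotient}
G/S \cong Q/Z
\end{equation}
as abstract groups. An abelian \tdlc group is residually discrete, so $[G,G]$ is dense in $G$. Therefore
\begin{equation}\label{eq:derived}
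S \le [G,G].
\end{equation}

Since $S$ is dense, we can fix a finite symmetric set $A \subseteq S \cap \Sigma$ with $\Sigma = AU$.

We shall use the following elementary fact. If a group $H$ is generated by a commensurated subgroup $L$ and a countable set, then $|H:L|$ is countable. Indeed, each double coset $LhL$ is a finite union of left cosets of $L$, and hence so is any finite product of double cosets.

The next lemma is close to the continuity results of \cite[\S7.3]{CRW1}; we give a direct proof.

\begin{lem}\label{lem:S}
\begin{enumerate}[(i)]
\item We have $G = \langle A,U \rangle$ and $S = \langle A,K \rangle$. The index $|S:K|$ is countable.
\item For each $a \in S$, we have $v^a \in vK$ for all $v$ in some identity neighbourhood of $G$.
\item $Z$ is countable and is contained in $\QZ(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\langle A \rangle U\Sigma = \langle A \rangle \Sigma = \langle A \rangle U$. As $\Sigma$ is a symmetric generating set, it follows that $G = \langle A \rangle U = U\langle A \rangle$. Since $U$ normalises $K$, every conjugate of $K$ is a conjugate by an element of $\langle A \rangle$. So $S = \langle A,K \rangle$. The index is countable because $K$ is commensurated.

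(ii) Suppose first that $a \in K^g$ for some $g \in G$. For $v \in U^g$ we have $[v,a] \in K^g$, and $[v,a] \to 1$ as $v \to 1$. Since $K \cap K^g$ is open in $K^g$, we have $[v,a] \in K$ for $v$ sufficiently close to $1$, as required. Next, if the conclusion holds for $a$ and for $b$, then $v^{ab} \in v^aK = vK$ for $v$ sufficiently close to $1$. Every element of $S$ is a finite product of elements of conjugates of $K$, so (ii) follows.

(iii) Countability follows from (i). For $a \in S \cap U$, part (ii) says that $aK$ has open centraliser in $Q$.
\end{proof}

\subsection{Perfect groups}

A profinite group with dense quasi-centre can be infinite and perfect, as an infinite product of non-abelian finite simple groups shows. The next lemma excludes this behaviour for $Q$. It uses an idea that goes back to Wielandt \cite{Wielandt}: a non-abelian simple section is covered by a canonical minimal subgroup.

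\begin{lem}\label{lem:nonabelian}
Only finitely many open normal subgroups of $Q$ have non-abelian simple quotient.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:S}(ii), there is an open normal subgroup $V$ of $U$ such that $V \le U_2$ and
\begin{equation}\label{eq:trivial}
v^a \in vK \qquad (v \in V,\ a \in A).
\end{equation}
Let $M \ge K$ be an open normal subgroup of $U$ such that $U/M$ is non-abelian and simple. It suffices to show that $V \le M$. Suppose not. Then $V$ maps onto $U/M$, and hence so does $U_1$.

Let $\mcJ$ be the set of closed normal subgroups of $U_1$ that are not contained in $M$. Each member of $\mcJ$ maps onto $U/M$. If $J_1,J_2 \in \mcJ$, then $[J_1,J_2]$ also maps onto the perfect group $U/M$, so $J_1 \cap J_2 \in \mcJ$. By compactness of $U_1 \smallsetminus M$, the intersection $J$ of all members of $\mcJ$ belongs to $\mcJ$. We have $J \le V$, since $V \in \mcJ$. Also $J$ is normal in $U$, since $U$ permutes $\mcJ$.

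Let $a \in A$. By \eqref{eq:shift}, $J^a$ is contained in $U_1$, and it is normalised by $U^a \ge U_1$. By \eqref{eq:trivial}, it has the same image in $U/M$ as $J$ does. So $J^a \in \mcJ$, and therefore $J \le J^a$. As $A$ is symmetric, $J$ is normal in $\langle A,U \rangle = G$. Applying \eqref{eq:trivial} again, we see that $A$ normalises $J \cap M$, so this subgroup is normal in $G$ as well.

Thus $G$ acts continuously on the finite group $J/(J \cap M) \cong U/M$. The kernel of the action is an open normal subgroup of $G$. It does not contain $J$, because $U/M$ is non-abelian. This contradicts $\Res(G)=G$.
\end{proof}

\begin{lem}\label{lem:centre}
Suppose that some finite subset of $Z$ is contained in no proper closed normal subgroup of $Q$. Then the centre of $Q$ is open, and $S=[G,G]$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:S}(iii), each element of $Z$ has open centraliser in $Q$, and hence finitely many conjugates. So $Q$ is topologically generated by finitely many elements with open centraliser, and its centre is open. Let $V$ be the preimage in $U$ of that centre. Then $G=SV$, because $S$ is dense, and $[V,V] \le K \le S$. Hence $G/S$ is abelian, and \eqref{eq:derived} gives $S=[G,G]$.
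\end{proof}

\begin{thm}\label{thm:perfect}
With the notation of \S\ref{sec:setup}, the following are equivalent.
\begin{enumerate}[(i)]
\item $S=G$; that is, $G$ has no proper dense normal subgroup.
\item $G$ is perfect.
\item $Q/\overline{[Q,Q]}$ is finite.
\item $K$ is open.
\end{enumerate}
\end{thm}

\begin{proof}
That (i) implies (ii) follows from \eqref{eq:derived}.

Assume (ii). By \eqref{eq:quotient} the group $Q/Z$ is perfect, so $Q = Z[Q,Q]$. Since $Z$ is countable, the compact group $Q/\overline{[Q,Q]}$ is countable, and hence finite by the Baire category theorem. So (iii) holds.

Assume (iii). Together with Lemma~\ref{lem:nonabelian}, it shows that $Q$ has only finitely many maximal proper open normal subgroups. As $Z$ is dense, we can choose an element of $Z$ outside each of them. Every proper closed normal subgroup of a profinite group lies in a maximal proper open normal subgroup, so Lemma~\ref{lem:centre} applies. The centre of $Q$ thus has finite index, and $[Q,Q]$ is finite by Schur's theorem. By (iii), $Q$ is finite, which is (iv).

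Finally, if $K$ is open, then $S$ is both open and dense, so $S=G$.
\end{proof}

This proves Theorem~\ref{intro:perfect}.

\begin{ex}
Compact generation cannot be dropped from Theorems~\ref{intro:main} and~\ref{intro:perfect}. The following is a variant of examples in \cite{Willis} and \cite[\S1.1]{CRW2}. Divide $\bZ$ into blocks of five points, and let $B$ be the Cartesian product of the alternating groups of the blocks. Let $H$ be generated by $B$ and the finitary alternating group $\Alt(\bZ)$, with $B$ as a compact open subgroup. Then $\Alt(\bZ)$ is a countable dense normal subgroup of $H$. It is simple and has trivial centraliser, so $H$ is topologically simple. Both $B$ and $\Alt(\bZ)$ are perfect, so $H$ is perfect.
\end{ex}

\subsection{Compactly presented groups}

We use the following fact \cite[Proposition~8.A.10]{CH}. Let $H$ be a compactly generated locally compact group and let $N$ be a closed normal subgroup such that $H/N$ is compactly presented. Then $N$ is generated, as a normal subgroup of $H$, by a compact subset.

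\begin{prop}\label{prop:presented}
With the notation of \S\ref{sec:setup}, if $G$ is compactly presented then $S=[G,G]$.
\end{prop}

\begin{proof}
Consider the subgroup
\[ H = \{ (g,uK) \in G \times Q \mid gS = uS \}. \]
For each open subgroup $V$ of $U$, let $\widetilde V = \{(v,vK) \mid v \in V\}$. Then $H = (S \times 1)\widetilde U$. For $a \in S$ and $v$ close to $1$, Lemma~\ref{lem:S}(ii) gives
\[ (v,vK)^{(a,1)} = (v^a,vK) = (v^a,v^aK). \]
It follows that every $H$-conjugate of a subgroup $\widetilde V$ contains another subgroup of this form. These subgroups are therefore a base of identity neighbourhoods for a group topology on $H$, in which $\widetilde U \cong U$ is compact and open.

Since $K \times 1 \le \widetilde U$, Lemma~\ref{lem:S}(i) shows that $H$ is generated by $A \times 1$ and $\widetilde U$. So $H$ is compactly generated. The first projection $H \to G$ is continuous, open and surjective. Its kernel $1 \times Z$ meets $\widetilde U$ trivially, so it is discrete. By the fact quoted above, $1 \times Z$ is the normal closure in $H$ of a finite set. Equivalently, $Z$ is the normal closure in $Q$ of a finite set. As $Z$ is dense in $Q$, Lemma~\ref{lem:centre} applies.
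\end{proof}

\section{Compactly generated simple groups}

Now let $G \in \sclass$. Since $G$ is non-discrete and topologically simple, $\Res(G)=G$, and we keep the notation of \S\ref{sec:setup}. An infinite profinite group is not topologically simple, so $G$ is not compact. The normal core of $U$ is therefore trivial; that is, $\bigcap_n U_n = 1$.

\subsection{Fixed points in the structure lattice}\label{sec:lattice}

The fixed points of $G$ in $\lnorm(G)$ are the classes $[L]$ of the commensurated compact locally normal subgroups $L$. We have $[L] \le [L']$ exactly when $L \cap L'$ is open in $L$.

\begin{proof}[Proof of Theorem~\ref{intro:monolith}]
The subgroup $S=G^\flat$ is dense, hence non-trivial, so (i) is a case of Theorem~\ref{intro:core}(iii).

Since $S \neq 1$ we have $K \neq 1$. So $K$ is infinite by Lemma~\ref{lem:minimal}, and $[K]$ is a non-zero fixed point by Lemma~\ref{lem:stable}. Let $L$ be any infinite commensurated compact locally normal subgroup, and let $D$ be its normal closure in $G$. Then $K \le S \le D$. As $G$ is $\sigma$-compact and $L$ has open normaliser, $L$ has countably many conjugates. Each of them is covered by finitely many cosets of $L$. Thus $D$ is generated by $L$ and a countable set, and $|D:L|$ is countable. The closed subgroup $K \cap L$ then has countable index in $K$, so it is open in $K$ by the Baire category theorem. Hence $[K] \le [L]$, which proves (ii).

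As $K$ is compact and commensurated, $S$ carries a \tdlc group topology in which $K$, with its given topology, is open; see \cite[\S7.1]{CRW1}. This topology is non-discrete because $K$ is infinite. The group $S$ is compactly generated by Lemma~\ref{lem:S}(i), and it is simple by (i). This proves (iii). Part (iv) is Proposition~\ref{prop:presented}.
\end{proof}

\subsection{Uniform normal generation}\label{sec:classes}

\begin{proof}[Proof of Theorem~\ref{intro:classes}]
Let $C$ be the compact set $U \smallsetminus U_1$. We first show that every $z \in U \smallsetminus \{1\}$ has a conjugate in $C$. We have $z \in U_m \smallsetminus U_{m+1}$ for some $m$. If $m \ge 1$, there is $s \in \Sigma$ with $z^s \notin U_m$, and $z^s \in U_{m-1}$ by \eqref{eq:shift}. The assertion follows by induction on $m$.

Write $\Sigma = a_1U \cup \dots \cup a_dU$. For $z \in C$, the normal closure of $z$ is dense, so each coset $a_iU$ contains a product of conjugates of $z^{\pm1}$. The cosets are open, so the same conjugating elements and exponents work for all elements near $z$. By compactness there is an integer $r$ with the following property: for every $z \in C$, each $a_iU$ contains a product $b_i$ of at most $r$ conjugates of $z^{\pm1}$.

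Apply Theorem~\ref{thm:commutator} with the representatives $b_1,\dots,b_d$. Each $[x,b_i]^{\pm1}$ is a product of two conjugates of $b_i^{\pm1}$. So every element of $K$ is a product of at most $4dr$ conjugates of $z^{\pm1}$. By the first paragraph, this holds for all $z \in U \smallsetminus \{1\}$.

Now let $g \in G \smallsetminus \{1\}$. Barnea--Ershov--Weigel \cite[Theorem~4.8]{BEW} proved that $\QZ(G)=1$ for every $G \in \sclass$. So some $v \in U \cap gUg\inv$ does not commute with $g$. Then $[v,g]$ is a non-trivial element of $U$, and it is a product of two conjugates of $g^{\pm1}$. We may therefore take $n = 8dr$.

If $G$ is perfect, then $K$ is open and its conjugates generate $G$, by Theorem~\ref{thm:perfect}. A compact subset is covered by finitely many cosets of $K$, so it lies in a finite product of conjugates of $K$. The last assertion follows.
\end{proof}

The passage from bounded normal generation to statements about abstract homomorphisms is a standard one; see for instance Dowerk--Thom \cite{DT}.

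\begin{cor}\label{cor:hom}
Let $G \in \sclass$, and let $H$ be either a compact group or a group with a separable bi-invariant metric. Then every abstract homomorphism $\phi \colon G \to H$ is trivial on $S$.
\end{cor}

\begin{proof}
Suppose that $\delta$ is a separable bi-invariant metric on $H$, and put $\|g\| = \delta(\phi(g),1)$. Let $\epsilon > 0$. Since $G$ is uncountable, two distinct elements of $G$ have images at distance less than $\epsilon$. So there is $g \neq 1$ with $\|g\| < \epsilon$. Theorem~\ref{intro:classes} gives $\|k\| \le n\epsilon$ for all $k \in K$, where $n$ does not depend on $\epsilon$. Hence $K \le \ker\phi$, and so $S \le \ker\phi$. The compact case follows, because the homomorphisms to finite-dimensional unitary groups separate the points of a compact group.
\end{proof}

\subsection{Criteria for abstract simplicity}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
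By Theorem~\ref{intro:monolith}, condition (i) says that $S=G$, and condition (iii) says that $K$ is open. So (i), (ii) and (iii) are equivalent by Theorem~\ref{thm:perfect}. Corollary~\ref{cor:hom} shows that (i) implies (iv). Every non-trivial abelian group has a non-trivial homomorphism to the circle, so (iv) implies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:local}]
If $G$ is locally hereditarily just infinite, then condition (iii) of Theorem~\ref{intro:main} holds. If $\overline{[U,U]}$ is open, carry out the construction of \S\ref{sec:setup} with this choice of $U$. Then $Q/\overline{[Q,Q]}$ is a quotient of the finite group $U/\overline{[U,U]}$, so $S=G$ by Theorem~\ref{thm:perfect}.
\end{proof}

\begin{rem}
Let $G \in \sclass$ have a non-trivial contraction group. By \cite{CRWTits}, the Tits core $G^\dagger$ is then the smallest non-trivial normal subgroup of $G$, so $G^\dagger=S$. In particular, the Tits core contains an infinite commensurated compact locally normal subgroup, and it is the whole of $G$ when $G$ is perfect.
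\end{rem}

For any $G \in \sclass$, equation \eqref{eq:quotient} exhibits $G/S$ as the quotient of a profinite group by a countable dense quasi-central subgroup. We have shown that this quotient is abelian when $G$ is compactly presented, but our methods do not decide the following.

\begin{que}
Is $[G,G]$ abstractly simple for every $G \in \sclass$?
\end{que}

\begin{thebibliography}{99}

\bibitem{BEW} Y.~Barnea, M.~Ershov and T.~Weigel, Abstract commensurators of profinite groups, \emph{Trans. Amer. Math. Soc.} 363 (2011), 5381--5417.

\bibitem{CM} P.-E.~Caprace and N.~Monod, Decomposing locally compact groups into simple pieces, \emph{Math. Proc. Cambridge Philos. Soc.} 150 (2011), 97--128.

\bibitem{CRWes} P.-E.~Caprace, C.~D.~Reid and P.~Wesolek, Approximating simple locally compact groups by their dense locally compact subgroups, arXiv:1706.07317.

\bibitem{CRWTits} P.-E.~Caprace, C.~D.~Reid and G.~A.~Willis, Limits of contraction groups and the Tits core, \emph{J. Lie Theory} 24 (2014), 957--967.

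\bibitem{CRW1} P.-E.~Caprace, C.~D.~Reid and G.~A.~Willis, Locally normal subgroups of totally disconnected groups. Part I: General theory, arXiv:1304.5144.

\bibitem{CRW2} P.-E.~Caprace, C.~D.~Reid and G.~A.~Willis, Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups, arXiv:1401.3142.

\bibitem{CER} L.~Carbone, M.~Ershov and G.~Ritter, Abstract simplicity of complete Kac--Moody groups over finite fields, \emph{J. Pure Appl. Algebra} 212 (2008), 2147--2162.

\bibitem{Many} I.~Castellano, J.~Fari\~na-Asategui, M.~E.~Garciarena, B.~Marchionna, M.~Quick, C.~D.~Reid, S.~M.~Smith, S.~Tornier, M.~Vannacci and J.~S.~Wilson, Uncountably many local isomorphism types of compactly generated simple groups, arXiv:2609.17410.

\bibitem{CH} Y.~Cornulier and P.~de la Harpe, \emph{Metric geometry of locally compact groups}, EMS Tracts in Mathematics 25, European Mathematical Society, 2016.

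\bibitem{DT} P.~A.~Dowerk and A.~Thom, Bounded normal generation and invariant automatic continuity, \emph{Adv. Math.} 346 (2019), 124--169.

\bibitem{Marquis} T.~Marquis, Abstract simplicity of locally compact Kac--Moody groups, \emph{Compos. Math.} 150 (2014), 713--728.

\bibitem{Nikolov} N.~Nikolov, Algebraic properties of profinite groups, arXiv:1108.5130.

\bibitem{NS} N.~Nikolov and D.~Segal, Generators and commutators in finite groups; abstract quotients of compact groups, \emph{Invent. Math.} 190 (2012), 513--602.

\bibitem{Tits} J.~Tits, Algebraic and abstract simple groups, \emph{Ann. of Math.} 80 (1964), 313--329.

\bibitem{Wes} P.~Wesolek, Elementary totally disconnected locally compact groups, \emph{Proc. Lond. Math. Soc.} 110 (2015), 1387--1434.

\bibitem{Wielandt} H.~Wielandt, Eine Verallgemeinerung der invarianten Untergruppen, \emph{Math. Z.} 45 (1939), 209--244.

\bibitem{Willis} G.~A.~Willis, Compact open subgroups in simple totally disconnected groups, \emph{J. Algebra} 312 (2007), 405--417.

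\end{thebibliography}

\end{document}
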